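\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\d{\mathrm{d}}
\def\Cset{\mathbb{C}}
\def\Rset{\mathbb{R}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}

\title[Nonintegrability of light rays]
{Nonintegrability of light rays in stationary axisymmetric vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Light rays in the Kerr spacetime are integrable because of Carter's constant.
We prove that no other asymptotically flat, stationary and axisymmetric vacuum spacetime of nonzero mass has this property,
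even when the additional first integral may be any rational function of the momenta
and need only be conserved along null geodesics.
It follows that these spacetimes have no hidden conformal Killing tensor of any rank
and that their geodesic flows are meromorphically nonintegrable.
This covers the Zipoy--Voorhees metrics for all nontrivial values of the parameter.
We use the two symmetries to pass to a planar system,
and determine when the quadratures solving its variational equations at complex infinity are rational.
\end{abstract}

\maketitle

\section{Introduction}

Stationary axisymmetric solutions of the vacuum Einstein equations describe the exterior of rotating stars and black holes.
The integrability of their geodesics has been discussed ever since Carter \cite{C} found a fourth first integral for the Kerr metric.
Outside a large ball such a solution has the Weyl--Papapetrou form
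\begin{equation}\label{eq:g}
g=-f(\d t-w\,\d\phi)^2+f^{-1}\bigl(e^{2k}(\d\rho^2+\d z^2)+\rho^2\d\phi^2\bigr),
\end{equation}
where $f,w,k$ depend on $(\rho,z)=(r\sin\theta,r\cos\theta)$ only.
Put $\zeta=z+i\rho$, $\eta=z-i\rho$ and $N=1/f$.
Let $\chi$ be the twist potential and define $\xi$ by $f+i\chi=(1-\xi)/(1+\xi)$.
The field equations \cite{E} are
\begin{equation}\label{eq:E}
\begin{gathered}
(\xi\bar\xi-1)\nabla^2\xi=2\bar\xi\,\nabla\xi\cdot\nabla\xi,\\
k_\zeta=\frac{(\zeta-\eta)\xi_\zeta\bar\xi_\zeta}{(1-\xi\bar\xi)^2},\qquad
w_\zeta=\tfrac12(\zeta-\eta)N^2\chi_\zeta,
\end{gathered}
\end{equation}
together with those obtained by exchanging $\zeta$ and $\eta$.
Here $\nabla$ refers to Euclidean $\Rset^3$.
Throughout the paper we assume that $g$ is smooth for $r>r_0$, that $k=w=0$ on the axis, and that
\begin{equation}\label{eq:AF}
\xi=M/r+o(1/r),\qquad \nabla\xi=O(1/r^2),\qquad M\in\Rset\setminus\{0\}.
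\end{equation}
Nothing is assumed about horizons, singularities or matter in $r\le r_0$.

The geodesic flow has the first integrals $H=\frac12g^{-1}(p,p)$, $E=-p_t$ and $L=p_\phi$.
We call a function on phase space \emph{invariant} if it commutes with $E$ and $L$.
One more invariant first integral makes the flow Liouville integrable.
Numerical experiments led Brink \cite{Br} to suggest that such integrals exist for metrics other than Kerr.
The opposite conjecture, that only Kerr is integrable, is stated by Markakis \cite{Ma}
and is a working assumption in several proposed tests of the Kerr hypothesis.
A perturbative obstruction near the Schwarzschild metric was found by Flanagan and Hinderer \cite{FH}.
Killing tensors have been excluded in rank two \cite{Ko} and rank three \cite{V1} for classes of static metrics,
and up to rank eleven for individual metrics \cite{KM,V2}.
Baines \cite{Ba} characterizes Kerr under several separability hypotheses.

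Polynomials in the momenta are not the only possible integrals:
there are vacuum metrics with irreducible rational ones \cite{AHT}.
For this wider class, the closest result known to us is due to Maciejewski, Przybylska and Stachowiak \cite{MPS},
who applied the Morales--Ramis theory to one member of the static Zipoy--Voorhees family.

\begin{theorem}[\cite{MPS}]\label{thm:pre}
The geodesic flow of the Zipoy--Voorhees metric with $\delta=2$
has no invariant meromorphic first integral independent of $H,E,L$.
\end{theorem}

They also treated the null geodesics of this metric, and checked $\delta=1/2$.
Their method requires $\delta$ to be rational and needs a new computation for each value.
Two questions therefore arise:
\begin{itemize}
\item
Does Theorem~\ref{thm:pre} hold for every $\delta\ne0,\pm1$, and indeed for every metric \eqref{eq:g} other than Kerr?
\item
Can the light rays alone be integrable in a metric \eqref{eq:g} other than Kerr?
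\end{itemize}
The second question concerns the motion that produces shadows and lensed images.
It involves only the null cone $\cN=\{H=0\}$, so the mass of the particle is not available as a parameter.
We use the following notion.

\begin{definition}\label{dfn:1}
The light rays of \eqref{eq:g} are \emph{rationally integrable}
if there is an invariant function $F=F_1/F_2$ such that
\begin{enumerate}
\item[\rm(i)]
$F_1,F_2$ are polynomials in the momenta whose coefficients are independent of $t$ and real analytic for large $r$,
and $F_2\not\equiv0$ on $\cN$;
\item[\rm(ii)]
$F|_{\cN}$ is constant along null geodesics and is not a function of $E$ and $L$.
\end{enumerate}
\end{definition}

In this paper we answer both questions.
By a Kerr metric we mean a member of the family with any $M\ne0$ and $a\in\Rset$.

\begin{theorem}\label{thm:1}
The light rays of \eqref{eq:g} are rationally integrable if and only if $g$ is a Kerr metric for large $r$.
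\end{theorem}

\begin{theorem}\label{thm:2}
Suppose that $g$ is not a Kerr metric. Then:
\begin{enumerate}
\item[\rm(i)]
Every invariant conformal Killing tensor with analytic coefficients, of any rank,
is a polynomial in $\partial_t,\partial_\phi$ plus a multiple of $g^{-1}$.
\item[\rm(ii)]
The geodesic flow has no invariant first integral which is independent of $H,E,L$ and meromorphic,
that is, a quotient of two $t$-independent functions that are real analytic near the zero section over $\{r>r_0\}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ZV}
For every real $\delta\neq0,\pm1$, the Zipoy--Voorhees metric has rationally nonintegrable light rays
and a meromorphically nonintegrable geodesic flow.
\end{corollary}

These statements concern integrals of the stated classes.
They make no claim about chaotic real orbits, or about integrals that are merely smooth.

Our approach resembles that of Acosta-Hum\'anez and Yagasaki \cite{AY}.
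They remove a circular symmetry to reach a planar system,
and solve its higher-order variational equations \cite{MRS} along an invariant curve by quadratures.
They then show that integrability forces these quadratures to be rational,
which can be tested on the poles of a first-order linear equation.
Our proof has similar steps, with the invariant curve placed at $\zeta=\infty$.
Two features differ. The metric contains an arbitrary function $\alpha$ of one variable,
and the monodromy of the first-order variational equation is trivial,
so that the Galois criterion of \cite{AY} does not apply as it stands.
We obtain rationality of the quadratures from rationality of $F$ in the momenta instead.
This leaves two infinite families of candidates for $\alpha$.
One is excluded by a logarithm at fourth order,
and the other by the holonomy of a self-similar limit.

We also use several classical devices:
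the expansion of a first integral along isotropic directions \cite{Bi},
the passage to leading terms \cite{Z},
Abel transforms of characteristic data \cite{HE},
and commutators of maps tangent to the identity to different orders \cite{N}.

The paper is arranged as follows.
Section~2 contains the reduction to a planar system.
Section~3 studies its variational equations and produces the two families.
Theorem~\ref{thm:1} is proved in Section~4,
and Theorem~\ref{thm:2} and Corollary~\ref{cor:ZV} in Section~5.

\section{Reduction of the light rays to a planar system}

Let $u=1/r$. We first describe the metric near infinity.
Part~(i) of the following lemma is a version of the analyticity theorem of Beig and Simon \cite{BS}.

\begin{lemma}\label{lem:2a}\
\begin{enumerate}
\item[\rm(i)]
$\xi=u\,\Xi(1/\zeta,1/\eta)$, where $\Xi$ is symmetric and holomorphic near $0$, and $\Xi(0)=M$.
\item[\rm(ii)]
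Near the origin, $k$ is holomorphic in $(1/\zeta,1/\eta)$ and $uw$ is holomorphic in $(\zeta^{-1/2},\eta^{-1/2})$.
Both $k$ and $w$ are analytic in $(u,\cos\theta)$, with $k=O(u^2)$ and $w=O(u)$.
\item[\rm(iii)]
The metric is determined by the function $\Xi(0,\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As a function of the inverted point $\tilde x=x/r^2\in\Rset^3$, $\Xi=r\xi$ satisfies
\begin{equation}\label{eq:Kel}
(u^2\Xi\bar\Xi-1)\nabla^2\Xi
=2\bar\Xi\bigl(u^2\nabla\Xi\cdot\nabla\Xi+2\Xi\,\tilde x\cdot\nabla\Xi+\Xi^2\bigr),
\qquad u^2=|\tilde x|^2 .
\end{equation}
By \eqref{eq:AF}, $\Xi$ and $u\nabla\Xi$ are bounded, and hence so is $\nabla^2\Xi$.
The singularity at $\tilde x=0$ is therefore removable, and $\Xi$ is analytic by elliptic regularity \cite{Mo}.
Axisymmetry gives (i).

By \eqref{eq:E}, the derivatives of $k$ with respect to $1/\zeta$ and $1/\eta$
are holomorphic multiples of $1/\zeta-1/\eta$. This proves the claims on $k$.
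Since $M$ is real, $\chi=O(u^2)$. Hence $w_\theta=O(u)$, and $w\to0$ as $u\to0$.
Moreover $w_u=\pm u^{-2}N^2\chi_\theta\sin\theta$,
and $N^2\chi_\theta\sin\theta$ is a convergent series in the monomials $u^je^{il\theta}$ with $j\ge2$ and $|l|\le j$.
Integration in $u$ proves the claims on $w$.

By \eqref{eq:Kel}, the lowest homogeneous part of the difference of two solutions $\Xi$ is harmonic.
It is thus a nonzero multiple of $u^jP_j(\cos\theta)$, with $P_j$ a Legendre polynomial.
Its restriction to $1/\zeta=0$ is a nonzero multiple of $\eta^{-j}$, which gives (iii).
\end{proof}

From now on $\zeta$ and $\eta$ are independent complex variables,
and $\bar\xi$ is the holomorphic extension of the conjugate of $\xi$.
Put $y=\zeta^{1/2}$ and expand at $y=\infty$:
\[
\xi=\frac{\alpha}{y}+\frac{\alpha_3}{y^3}+\cdots,\qquad
\bar\xi=\frac{\beta}{y}+\frac{\beta_3}{y^3}+\cdots,\qquad
k=k_0+O(y^{-2}).
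\]
Since $k_0=O(\eta^{-2})$, there is a coordinate $v=\eta+O(1/\eta)$ with $\d v=e^{2k_0}\d\eta$.
We regard all the coefficients as functions of $v$, and a prime denotes $\d/\d v$.
The function $\alpha$ is $v^{-1/2}$ times a convergent series in $1/v$ with constant term $M$,
and $\beta$ has the conjugate coefficients.
A translation in $z$ translates $v$ by a real constant. Write
\[
\alpha=X+iY,\quad \beta=X-iY,\quad \alpha_3=X_3+iY_3,\quad \beta_3=X_3-iY_3,
\]
and set $A=\alpha\beta$, $W=XY'-X'Y$ and $C=XX_3+YY_3$.

We have $\nabla^2\xi=4\xi_{\zeta\eta}-2(\xi_\zeta-\xi_\eta)/(\zeta-\eta)$ and $\nabla\xi\cdot\nabla\xi=4\xi_\zeta\xi_\eta$.
Comparing powers of $y$ in \eqref{eq:E}, we find
\begin{equation}\label{eq:rec}
\eta''=2\alpha'\beta',\qquad
\alpha_3'=\tfrac14\alpha\eta'+\tfrac12\eta\alpha'-\alpha\beta\alpha',
\end{equation}
the same equation for $\beta_3$ with $\alpha$ and $\beta$ exchanged, and
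\begin{align*}
N&=1+\frac{2X}{y}+\frac{2A}{y^2}+\frac{2X_3+*}{y^3}+\frac{4C+*}{y^4}+\cdots,\\
k&=k_0-\frac{A}{4y^2}-\frac{3C+*}{4y^4}+\cdots,\qquad
w=Yy+\omega-\frac{3Y_3+*}{y}+\cdots,\qquad \omega'=2W.
\end{align*}
Each $*$ stands for a polynomial in $X,Y,\eta$.
By the first equation of \eqref{eq:rec} and Lemma~\ref{lem:2a}(iii), \emph{the function $\alpha(v)$ determines the metric}.

We now fix $E=1$ and eliminate $t$ and $\phi$. The null cone becomes $2p_yp_v=U$, where
\[
U=y\,e^{2(k-k_0)}\Bigl(N^2+\frac{4(w-L)^2}{(\zeta-\eta)^2}\Bigr)=y+\sum_{j\ge1}U_j(v)\,y^{1-j}.
\]
For large $\eta$ the series converges when $|y|^2>|\eta|$. The expansions above give
\begin{equation}\label{eq:U}
\begin{gathered}
U_1=4X,\qquad U_2=\tfrac{15}{2}A,\qquad U_3=4X_3+8Y(\omega-L)+*,\\
U_4=\tfrac{29}{2}XX_3-\tfrac{35}{2}YY_3+4(\omega-L)^2+*.
\end{gathered}
\end{equation}
The function $U$ is quadratic in $L$, and the coefficients of $L$ and $L^2$ are
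\begin{equation}\label{eq:UL}
-\frac{8Y}{y^2}-\frac{8\omega}{y^3}+O(y^{-4})
\qquad\text{and}\qquad
\frac{4}{y^3}+\frac{8\eta-2A}{y^5}+O(y^{-7}).
\end{equation}
With $p=\sqrt2\,p_v$ and with $y$ as the independent variable, the light rays obey the planar system
\begin{equation}\label{eq:pl}
\frac{\d v}{\d y}=\frac{U}{p^2},\qquad \frac{\d p}{\d y}=\frac{U_v}{p}.
\end{equation}
Its Hamiltonian is $U/p$, and its orbits are the geodesics of the complex metric $U\,\d y\,\d v$.
A series $F=\sum_{j\ge0}f_j(y,v)p^{d-j}$ is a first integral of \eqref{eq:pl} if and only if
\begin{equation}\label{eq:tr}
\partial_yf_0=\partial_yf_1=0,\qquad
\partial_yf_{j+2}=-U\,\partial_vf_j-(d-j)U_vf_j .
\end{equation}

We shall repeatedly use Kronecker's criterion.
A series is a rational function of bounded degree exactly when
the linear equations for a numerator and a denominator have a nontrivial solution,
that is, when certain determinants in its coefficients vanish.
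Rationality therefore persists under analytic continuation of the coefficients.
The numerator and denominator can be taken over the field that the coefficients generate.

\begin{proposition}\label{prop:2b}
Suppose that the light rays are rationally integrable.
Then there is a large $v_0$ such that, with $\cM$ the field of meromorphic germs at $v=v_0$,
the system \eqref{eq:pl} has a first integral
\[
F\in\cM((1/y))(p,L),\qquad F\notin\Cset(L).
\]
\end{proposition}

\begin{proof}
After rescaling the momenta we may assume that $F$ is defined and is not a function of $L$ on $\cN\cap\{E=1\}$.
Let $J\in T^*S^2$ denote the angular variables and their momenta. On this set $p_r=\pm\sqrt Q$, where
\[
Q=e^{2k}N^2-u^2|J|^2-u^2\,\frac{(e^{2k}-1)L^2+e^{2k}(w^2-2wL)}{\sin^2\theta}.
\]
By Lemma~\ref{lem:2a}, $Q$ is analytic on $(-u_0,u_0)\times T^*S^2$ and equals $1+4Mu+O(u^2)$.
With $u$ as the independent variable, the rays are the orbits of the Hamiltonian $\pm u^{-2}(\sqrt Q-\sqrt{1+4Mu})$ on $T^*S^2$.
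This Hamiltonian is analytic across $u=0$ for bounded $J$.

Transport by its flow extends both branches of $F$ meromorphically to a neighbourhood of $u=0$, $|J|=0$.
Write $F=F^++p_rF^-$, with $F^\pm$ rational in the angular momenta for $u>0$.
By Kronecker's criterion, $F^\pm$ have coefficients which are meromorphic in a complex neighbourhood of $\{0\}\times S^2$.
Restricting to a meridian, we see that $F$ is rational in $(p_r,p_\theta,L)$,
with coefficients that are $2\pi$-periodic in $\theta$ and meromorphic for small $|u|$ and $|\operatorname{Im}\theta|$.

We have $u=1/(y\eta^{1/2})$ and $e^{i\theta}=y/\eta^{1/2}$.
So for $v$ near a large $v_0$, this domain contains an annulus in $y$ just outside the circle $|y|^2=|\eta|$.
There $F$ is single-valued and rational in $(p,L)$. Expand it at $p=\infty$.
By \eqref{eq:tr}, each $f_j$ is a single-valued primitive in $y$ of an expression in the preceding coefficients.
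By induction, it is a Laurent series in $1/y$ which is polynomial in $L$ up to a denominator independent of $y$.
Thus $f_j\in\cM((1/y))(L)$, and Kronecker's criterion completes the proof.
\end{proof}

\section{Nonintegrability of the planar system}

In this section $F$ is the first integral of Proposition~\ref{prop:2b}.

\subsection{Variational equations at infinity}

Replace $(y,p,L)$ with $(y/\eps,p/\eps,\ell/\eps^2)$.
By \eqref{eq:U} and \eqref{eq:UL}, the system \eqref{eq:pl} keeps its form, with Hamiltonian $h_0+\eps h_1+\eps^2h_2+\cdots$, where
\begin{gather*}
ph_0=y+\frac{4\ell^2}{y^3},\qquad ph_1=4X-\frac{8\ell Y}{y^2},\\
ph_2=\frac{15A}{2y}-\frac{8\ell\omega}{y^3}+\frac{\ell^2(8\eta-2A)}{y^5}.
\end{gather*}
The integral becomes a Laurent series in $\eps$ with coefficients in $\cM(y,p,\ell)$.
We discard the initial terms that depend on $\ell$ only and divide by a power of $\eps$.
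This gives a first integral $F_0+\eps F_1+\cdots$ with $F_0\notin\Cset(\ell)$.

Introduce
\[
x=\frac{y}{\sqrt2\,p},\quad \kappa=\frac{\ell}{p^2},\quad
s=v-x^2+\frac{\kappa^2}{x^2},\quad x_\pm=x\pm\frac{i\kappa}{x},\quad s_\pm=s\mp2i\kappa,
\]
so that $v=s_\pm+x_\pm^2$.
The change $(p,v)\mapsto(p,s)$ is canonical and removes $h_0$.
Let $\{G,h\}=G_ph_s-G_sh_p$. In the variables $(y,p,s)$ we have
\begin{equation}\label{eq:VE}
\partial_yF_0=0,\qquad
\partial_yF_1=-\{F_0,h_1\},\qquad
\partial_yF_2=-\{F_1,h_1\}-\{F_0,h_2\}.
\end{equation}
We take $p$ large, $s$ near $v_0$, and $y$ in an annulus about $|y|^2=2|\ell|$, so that $v$ stays near $v_0$.
The involutions $y\mapsto-y$ and $y\mapsto2i\ell/y$ preserve this annulus and the function $v-s$.
They act on $(x_+,x_-)$ by the signs $(-,-)$ and $(+,-)$, respectively.
Since $F_0$ is invariant under both and is rational in $(y,p,\ell)$ for fixed $v$,
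\emph{$F_0$ is a rational function of $(p,s,\ell)$}.

A direct computation gives $h_1\d y=2\sqrt2\,(\alpha\,\d x_-+\beta\,\d x_+)$.
Let $S$ be the primitive of this form which is odd in $y$, and put
\[
b_-=\int_0^{x_-}\alpha'(s_-+\tau^2)\,\d\tau,\qquad
b_+=\int_0^{x_+}\beta'(s_++\tau^2)\,\d\tau .
\]
Since $\partial_px_\pm=-x_\pm/p$ and $\partial_ps_\pm=\pm4i\kappa/p$, we obtain
\begin{equation}\label{eq:S}
S_s=2\sqrt2\,(b_-+b_+),\qquad
S_p=-\frac{2\sqrt2}{p}\bigl(4i\kappa(b_--b_+)+\alpha x_-+\beta x_+\bigr).
\end{equation}
We write $b_-=x_-\gamma(v,s_-)$. The function $\gamma(v,s)$ is holomorphic near $(v_0,v_0)$,
and is the only such solution of
\begin{equation}\label{eq:gam}
2(v-s)\gamma_v+\gamma=\alpha'(v).
\end{equation}

\begin{lemma}\label{lem:3a}
We have $\{F_0,K\}=0$, where
\begin{multline}\label{eq:K}
K=\frac{1}{2\pi i\,p}\oint\biggl(\frac{15A}{4\Delta}-\frac{2W\Delta}{\kappa}-\frac{D\Delta^3}{24\kappa^2}\\
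+\frac{4(8i\kappa\gamma+\alpha)\beta'(v-s_-)+4\alpha'\beta\,(v-s_+)}{\Delta}\biggr)\d v .
\end{multline}
Here $\gamma=\gamma(v,s_-)$, $\Delta^2=(v-s_-)(v-s_+)$, $D=\frac12(\alpha\beta''+\alpha''\beta)-3\alpha'\beta'$,
and the contour goes twice around the segment $[s_-,s_+]$.
The function $K$ is bilinear in $(\alpha,\beta)$ and holomorphic at $\ell=0$, and
\begin{equation}\label{eq:Kexp}
K=\frac{15A(s)}{2p}-\frac{40\,\ell\,W(s)}{p^3}+O(\ell^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:VE}, $F_1=-\{F_0,S\}+G(p,s)$ for some function $G$.
Integrate the last equation of \eqref{eq:VE} over a circle in $y$.
The term containing $G$ drops out, because $\oint h_1\d y=0$.
The Jacobi identity and an integration by parts give
\[
\oint\{\{F_0,S\},h_1\}\d y=\frac12\Bigl\{F_0,\oint\{S,h_1\}\d y\Bigr\}.
\]
Hence $F_0$ commutes with $K=\frac1{2\pi i}\oint(h_2\,\d y-S_p\,\d S_s)$.

Let $\Delta=x_+x_-$. Then $\d x/x=\d v/(2\Delta)$ and $2\kappa^2x^{-2}=\Delta-(v-s)$. We have
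\[
p\,h_2\,\d y=\Bigl(\tfrac{15}{2}A-4\kappa\omega x^{-2}+\kappa^2\bigl(2\eta-\tfrac12A\bigr)x^{-4}\Bigr)\frac{\d x}{x}.
\]
Integrate the second term by parts once and the third term twice,
discarding forms that are holomorphic in $v$.
Since $\omega'=2W$ and $(2\eta-\frac12A)''=-D$, this gives the first three terms of \eqref{eq:K}.

By \eqref{eq:S}, the form $-pS_p\,\d S_s$ differs by an exact form from
\[
8\bigl(8i\kappa\,b_-\beta'\,\d x_++\alpha\beta'x_-\d x_++\alpha'\beta\,x_+\d x_-\bigr),
\]
which gives the last term of \eqref{eq:K}.
Finally, expand $\Delta=(v-s)+2\kappa^2/(v-s)+\cdots$ and take residues at $v=s$.
No negative power of $\kappa$ remains.
To first order in $\kappa$, the second and last terms contribute $-8\kappa W$ and $-32\kappa W$ to $pK$.
This proves \eqref{eq:Kexp}.
\end{proof}

\subsection{Criteria for rationality of the quadratures}

For a point $v_i\in\Cset$ let
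\[
\cS_i=(v-v_i)^{-1/2}\,\Cset\bigl[1/(v-v_i)\bigr].
\]

\begin{lemma}\label{lem:3b}
There are finitely many distinct points $v_i$ such that
\[
\alpha=\sum_i\alpha_{(i)},\qquad \beta=\sum_i\beta_{(i)},\qquad \alpha_{(i)},\beta_{(i)}\in\cS_i .
\]
The solution of \eqref{eq:gam} corresponding to $\alpha_{(i)}$, or to $\beta_{(i)}$, lies in $\cS_i\otimes\Cset(s)$.
\end{lemma}

\begin{proof}
The function $-\{F_0,S\}$ is the odd part of $F_1$, so it is rational in $y$ for fixed $v$.
By \eqref{eq:S}, the same is true of $c_-b_-+c_+b_+$,
where $c_\pm$ is the derivative of $F_0$ with respect to $p$ at fixed $s_\pm$.
If $c_-$ vanished identically, then $F_0$, and hence $K$, would depend on $s_-$ and $\ell$ only.
This contradicts \eqref{eq:Kexp}. Similarly $c_+\not\equiv0$.
The involution $y\mapsto2i\ell/y$ fixes $c_\pm$ and $b_+$, and changes the sign of $b_-$.
So $b_-$ and $b_+$ are separately rational, and $\gamma\in\cM(s)$.

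Now consider the poles of $\gamma$ in $s$. None lies on $s=v$.
A pole that moved with $v$ would have a higher order in the first term of \eqref{eq:gam} than in the second.
Hence the poles are constants $v_i$.
Let $\sum_{j=1}^{J}\gamma_j(v)(s-v_i)^{-j}$ be the polar part at $v_i$, and set $\gamma_{J+1}=0$. Then
\[
2(v-v_i)\gamma_j'+\gamma_j=2\gamma_{j+1}',\qquad 1\le j\le J .
\]
By descending induction, $\gamma_j\in\cS_i$.
This polar part contributes $-2\gamma_1'$ to the left side of \eqref{eq:gam}, and we put $\alpha_{(i)}=-2\gamma_1$.

In the same way, the coefficients of the polynomial part of $\gamma$ are polynomials in $v$.
So $\alpha-\sum\alpha_{(i)}$ is a polynomial, and it vanishes because it tends to $0$ at infinity.
The argument for $\beta$ is identical.
\end{proof}

\begin{proposition}\label{prop:3c}
After a translation in $z$, one of the following holds for some integer $m\ge0$:
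\begin{enumerate}
\item[\rm(A)]
$\alpha=M(v+ia)^m(v-ia)^{-m-1/2}$ with $a\in\Rset\setminus\{0\}$;
\item[\rm(B)]
$\alpha=v^{-1/2}P(1/v)$, where $P$ is a polynomial of degree $m$ and $P(0)=M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $K=K[\alpha,\beta]$, and for $i\ne j$ let
\[
K_{ij}=K[\alpha_{(i)},\beta_{(j)}]+K[\alpha_{(j)},\beta_{(i)}].
\]
The Taylor coefficients of $K_{ij}$ in $\ell$ lie in $\sqrt{(s-v_i)(s-v_j)}\;\Cset(p,s)$,
and those of $K[\alpha_{(i)},\beta_{(i)}]$ are rational.
These square roots and $1$ are linearly independent over $\Cset(p,s)$, and $F_0$ is rational.
Therefore $\{F_0,K_{ij}\}=0$ for each pair.

By \eqref{eq:K}, $K_{ij}$ is a period of a differential on the elliptic curve branched over $s_-,s_+,v_i,v_j$.
For any two series in $v^{-1/2}\Cset\{1/v\}$ the leading terms of $W$ and $D$ cancel,
so that $W=O(v^{-3})$ and $D=O(v^{-5})$.
Thus the integrand is $O(v^{-2})$, and the differential has poles only at the branch points.
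It is odd under the elliptic involution, so it has no residues. Consequently
\[
K_{ij}=\mathfrak a\,\mathbf K(\lambda)+\mathfrak b\,\mathbf E(\lambda),\qquad
\lambda=\frac{(s_+-s_-)(v_i-v_j)}{(s_+-v_j)(s_--v_i)},
\]
where $\mathfrak a,\mathfrak b$ are algebraic in $(p,s)$,
and $\mathbf K,\mathbf E$ are complete elliptic integrals of the first and second kind over the given cycle.

The functions $1,\mathbf K,\mathbf E$ are linearly independent over the algebraic functions of $\lambda$.
The level curves of $F_0$ are algebraic, and $K_{ij}$ is constant on them.
So either $K_{ij}\equiv0$, or $\lambda$ is constant on these curves.

Suppose first that some $K_{ij}\not\equiv0$. Then $\{\lambda,K\}=0$.
The leading term of $\lambda$ in $\ell$ is a multiple of $p^{-2}(s-v_i)^{-1}(s-v_j)^{-1}$, so \eqref{eq:Kexp} gives
\begin{equation}\label{eq:A}
\alpha\beta=M^2\bigl((v-v_i)(v-v_j)\bigr)^{-1/2}.
\end{equation}
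The rational part $\sum_l\alpha_{(l)}\beta_{(l)}$ of the left side must vanish.
Each nonzero summand has a pole at $v_l$ and nowhere else, so every summand vanishes.
The remaining products $\alpha_{(l)}\beta_{(l')}$ then involve distinct square roots, and only one of them can be nonzero.
We may assume that $\alpha=\alpha_{(i)}$ and $\beta=\beta_{(j)}$, and then $v_j=\bar v_i$.
By \eqref{eq:A}, $\alpha$ can vanish only at $v_j$. This gives (A).

Suppose next that all the $K_{ij}$ vanish, and that $\alpha_{(i)}\beta_{(j)}\ne0$ for some $i\ne j$.
The first term of \eqref{eq:Kexp} gives $\alpha_{(j)}\beta_{(i)}=-\alpha_{(i)}\beta_{(j)}$.
Since $W=\frac i2(\alpha\beta'-\alpha'\beta)$, the second term then says that
$\alpha_{(j)}\beta_{(j)}/(\alpha_{(i)}\beta_{(i)})$ is constant.
This is impossible, because the numerator and denominator have different poles.
Hence only one point $v_i$ occurs. It is real, and (B) holds.
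\end{proof}

\section{Proof of Theorem~\ref{thm:1}}

We show that $m=0$ in both cases of Proposition~\ref{prop:3c}.
In this section $L$ is a fixed generic number, so that $F\in\cM((1/y))(p)$ is a nonconstant first integral.

We need a second form of \eqref{eq:pl}. Put $n=U^2/(2p^2)$ and $c=y/\sqrt n$, and let now $s=v-n$.
With $v$ as the independent variable, $\d n/\d v=U_y$ and $\d y/\d v=U/(2n)$. Hence
\begin{equation}\label{eq:cs}
\frac{\d c}{\d v}=G_s,\qquad \frac{\d s}{\d v}=-G_c,\qquad
G=\sum_{j\ge1}U_j(v)\,c^{1-j}(v-s)^{-j/2}.
\end{equation}
The first term of $G$ is removed by replacing $c$ with $c+\sigma(v,s)$, where $\sigma_v=\frac12U_1n^{-3/2}$.
The Hamiltonian then becomes $G_2/c+G_3/c^2+G_4/c^3+\cdots$, with
\begin{equation}\label{eq:G}
G_2=\frac{U_2}{n},\qquad
G_3=\frac{U_3}{n^{3/2}}-\frac{U_2\sigma}{n},\qquad
G_4=\frac{U_4}{n^2}-\frac{2\sigma U_3}{n^{3/2}}+\frac{U_2\sigma^2}{n}.
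\end{equation}

\subsection{Case (A)}

\begin{lemma}\label{lem:4a}
In case {\rm(A)}, the functions $\eta,\omega,\alpha_3',\beta_3'$ are algebraic.
If $m\ge1$, then $\alpha_3$ has a logarithmic singularity at $v=ia$, and $\beta_3$ does not.
\end{lemma}

\begin{proof}
Reversing $\phi$ if necessary, we may assume that $a>0$.
Put $v=a\cot\vartheta$, $\mathsf s=\sin\vartheta$, $\mathsf c=\cos\vartheta$ and $q=2m+\frac12$.
Then $\alpha=M(\mathsf s/a)^{1/2}e^{iq\vartheta}$ and $\beta=M(\mathsf s/a)^{1/2}e^{-iq\vartheta}$.
So $W$ is a multiple of $(v^2+a^2)^{-3/2}$, and \eqref{eq:rec} gives
\[
\eta'=\mathrm{const}+\frac{2M^2}{a^2}\Bigl(q^2\mathsf c+\frac{1-4q^2}{12}\,\mathsf c^3\Bigr).
\]
Since $\mathsf c=v/\sqrt{v^2+a^2}$, the first claim follows.

Let $\equiv$ denote equality modulo differentials of algebraic functions.
Note that $\alpha\,\d v\equiv0$. By \eqref{eq:rec},
\begin{align*}
\d\alpha_3&\equiv-\tfrac14\alpha\eta'\,\d v-\alpha\beta\,\d\alpha\\
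&\equiv\frac{M^3}{a^{3/2}}\Bigl(\frac{8q^2+1}{24}\,\mathsf s^{-3/2}\mathsf c
+\frac{4q^2-13}{24}\,\mathsf s^{1/2}\mathsf c-iq\,\mathsf s^{3/2}\Bigr)e^{iq\vartheta}\d\vartheta .
\end{align*}
Differentiate the products of $e^{iq\vartheta}$ with $\mathsf s^{-1/2}$, $\mathsf s^{3/2}$ and $\mathsf s^{1/2}\mathsf c$.
Omitting the factor $e^{iq\vartheta}\d\vartheta$, we obtain
\[
\mathsf s^{-3/2}\mathsf c\equiv2iq\,\mathsf s^{-1/2},\qquad
\mathsf s^{1/2}\mathsf c\equiv-\tfrac23iq\,\mathsf s^{3/2},\qquad
\mathsf s^{-1/2}\equiv\bigl(3-\tfrac43q^2\bigr)\mathsf s^{3/2}.
\]
Therefore
\[
\d\alpha_3\equiv\frac{iaM^3}{18}\,q\,(4q^2-1)(4q^2-7)\,(v+ia)^{m-3/2}(v-ia)^{-m-2}\,\d v .
\]
The constant factor is nonzero for $m\ge1$.
The residue of the remaining form at $ia$ is $\binom{m-3/2}{m+1}(2ia)^{-5/2}\ne0$.
Likewise, $\d\beta_3$ is equivalent to a multiple of $(v-ia)^{m-3/2}(v+ia)^{-m-2}\d v$, which has no residue at $ia$.
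\end{proof}

\begin{proposition}\label{prop:4b}
In case {\rm(A)} we have $m=0$.
\end{proposition}

\begin{proof}
Take for $\sigma$ the primitive that is odd in $\sqrt n$. Then
\[
\sigma=n^{-1/2}\bigl(-U_1(s)+U_1'(s)\,n+O(n^2)\bigr).
\]
We also have $\sigma=-U_1/\sqrt n+4\sqrt n\,(\gamma+\gamma^*)$, where $\gamma^*$ solves \eqref{eq:gam} for $\beta$.
So $\sigma$ is algebraic, and rational in $\sqrt n$ for fixed $v$, by Lemma~\ref{lem:3b}.
Hence $F$ is a Laurent series in $1/c$ with coefficients in $\cM(\sqrt n)$.

Let $\langle\cdot\rangle$ be $1/(4\pi i)$ times the integral in $v$ over a circle going twice around $s$.
It annihilates derivatives in $v$ and functions that are odd in $\sqrt n$.
After subtracting a constant from $F$, its leading term $\Phi c^d$ is nonconstant.
By \eqref{eq:G}, $\Phi$ depends on $s$ only.
Applying $\langle\cdot\rangle$ to the equation for $F$ at order $c^{d-2}$, we get $d\,\Phi A'+\Phi'A=0$.
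So $d\ne0$, and $\Phi$ is a multiple of $A(s)^{-d}$. A $d$-th root of $F$ thus gives a formal first integral
\[
I=c/A(s)+I_1+I_2/c+I_3/c^2+\cdots
\]
whose coefficients are algebraic in $s$ for fixed $v$.

The equation at order $c^0$ shows that $I_1=I_1(s)$.
Since $\langle G_3\rangle=0$, the equation at order $c^{-2}$ shows that $I_1$ is constant.
At orders $c^{-1}$ and $c^{-3}$ we then have
\begin{gather}
\partial_vI_2+\partial_s\bigl(G_2/A(s)\bigr)=0,\label{eq:I2}\\
\partial_vI_4+A(s)^2\,\partial_s\bigl(G_4/A(s)^3\bigr)+G_2\,\partial_sI_2-I_2\,\partial_sG_2=0.\label{eq:I4}
\end{gather}
Let $\varrho(s)=\sqrt{s^2+a^2}$, so that $A=M^2/\varrho$. The solutions of \eqref{eq:I2} are
\[
I_2=\frac{15\,\varrho(v)}{2\varrho(s)(v-s)}+\text{(a function of $s$)}.
\]
Therefore $I_2$ is algebraic in $(v,s)$ jointly.
Applying $\langle\cdot\rangle$ to \eqref{eq:I4}, we conclude that $(\langle G_4\rangle/A^3)'$ is an algebraic function of $s$.

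On the other hand, \eqref{eq:G} gives
\[
\langle G_4\rangle=U_4'+2(U_1U_3'-U_1'U_3)+\langle U_2\sigma^2/n\rangle .
\]
By \eqref{eq:U} and Lemma~\ref{lem:4a}, this differs by an algebraic function from
\[
\tfrac{29}{2}X'X_3-\tfrac{35}{2}Y'Y_3-32X'X_3=-\tfrac{35}{4}(\beta'\alpha_3+\alpha'\beta_3).
\]
If $m\ge1$, the coefficient of $\log(s-ia)$ in $(\langle G_4\rangle/A^3)'$ is a nonzero multiple of $(\beta'/A^3)'$.
This does not vanish identically, since $\beta'/A^3$ grows like $s^{3/2}$ at infinity.
We have reached a contradiction.
\end{proof}

\subsection{Case (B)}

Suppose that (B) holds with $m\ge1$.
Put $\mu=m+\frac12$ and $\nu=(2+1/\mu)^{1/2}$, and let $\varphi$ be the argument of the leading coefficient of $P$.
We study the system near $v=0$.
By \eqref{eq:rec}, $\eta$ is a Laurent polynomial in $v$ whose most singular term is $\eta_0v^{-2\mu}$, with $\eta_0>0$.
The most singular term of $\alpha$ is then $e^{i\varphi}\nu\,\eta_0^{1/2}v^{-\mu}$.

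\begin{lemma}\label{lem:4c}
Each $U_j$ is a Laurent polynomial in $v^{1/2}$ with a pole of order at most $j\mu$ at $v=0$.
Keeping only the terms of order exactly $j\mu$ turns $U$ into
\[
U^\circ=y\,(1-\tau^2)^{\nu^2/2}B,\qquad
B=(\cosh2\nu\psi+\cos\varphi\sinh2\nu\psi)^2+\frac{4\nu^2\tau^2\sin^2\varphi}{(1-\tau^2)^2},
\]
where $\tau=\eta_0^{1/2}v^{-\mu}/y$ and $\psi=\operatorname{artanh}\tau$.
\end{lemma}

\begin{proof}
As in \eqref{eq:rec}, the first equation of \eqref{eq:E} expresses the derivative of the coefficient of $y^{-j}$ in $\xi$
as a polynomial in $\eta$, the earlier coefficients of $\xi$ and $\bar\xi$, and their first derivatives.
All these coefficients are odd in $v^{1/2}$, so neither logarithms nor constants of integration occur.
By induction, the coefficient of $y^{-j}$ is a Laurent polynomial with a pole of order at most $j\mu$.
Its term of order $j\mu$ depends only on the most singular terms of $\alpha,\beta,\eta$.

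The equations for $k_\zeta$ and $w_\zeta$ then determine $k-k_0$ and $w-\omega$ term by term.
The most singular terms cancel in $W$, so $\omega-L$ is a Laurent polynomial with a pole of order less than $2\mu$.
It therefore does not contribute to $U^\circ$.

Thus $U^\circ$ is the potential of the homogeneous solution of \eqref{eq:E} with $\alpha=e^{i\varphi}\nu\eta^{1/2}$.
The function $\psi=\operatorname{artanh}\sqrt{\eta/\zeta}$ is harmonic, so this solution is
\begin{gather*}
\xi=e^{i\varphi}\tanh\nu\psi,\qquad \bar\xi=e^{-i\varphi}\tanh\nu\psi,\\
e^{2(k-k_0)}=(1-\tau^2)^{\nu^2/2},\qquad w=\nu\sqrt{\zeta\eta}\,\sin\varphi .
\end{gather*}
Substitution in the definition of $U$ gives the formula.
\end{proof}

By the \emph{limit system} we mean \eqref{eq:pl} with $U^\circ$ in place of $U$. It is invariant under
\begin{equation}\label{eq:sc}
(v,y,p)\mapsto(\eps v,\ \eps^{-\mu}y,\ \eps^{-m-1}p).
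\end{equation}

\begin{lemma}\label{lem:4d}
The limit system has a nonconstant first integral $F^\circ$ which is rational in $p$.
For $v$ near a generic point, the coefficients of its expansion at $p=\infty$
continue analytically along every path in $y$ avoiding $\tau=0,\pm1,\infty$.
\end{lemma}

\begin{proof}
Let $\cR$ be the ring of formal Laurent series $\sum_i\varphi_i(v)y^{-i}$ with the following two properties.
The $\varphi_i$ are polynomials of bounded degree in $\log v$ over the convergent Laurent series in $v^{1/2}$,
and the pole order of $v^{i\mu}\varphi_i$ at $v=0$ is bounded independently of $i$.
By Lemma~\ref{lem:4c}, $U\in\cR$.

We claim that the coefficients $f_j$ of $F$, continued along a path from $v_0$ to $0$ that avoids the zeros of $A$, lie in $\cR$.
Equation \eqref{eq:tr} determines $f_j$ from $f_{j-2}$ up to its $y$-independent term $g_j(v)$.
The absence of a term $1/y$ in $\partial_yf_{j+2}$ then gives a linear equation
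\[
Ag_j'+(d-j)A'g_j=\text{(terms already known)}.
\]
This is solved by one quadrature, which produces at worst powers of $\log v$ at $v=0$.
The claim follows by induction.
By Kronecker's criterion, $F$ is rational in $p$ over the fraction field of $\cR$.

Apply \eqref{eq:sc} to the powers of $v,y,p$ in $F$, leaving $\log v$ unchanged.
This substitution commutes with $v\partial_v$, $y\partial_y$ and $p\partial_p$.
It turns $F$ into a Laurent series in $\eps^{1/2}$
whose coefficients are rational in $p$ over $\Cset(v^{1/2},\log v)((1/y))$.
The first nonconstant coefficient $F^\circ$ is a first integral of the limit system.
By \eqref{eq:tr}, the coefficients of its expansion at $p=\infty$ are obtained by successive quadratures in $y$.
They therefore converge, and continue as stated.
\end{proof}

\begin{proposition}\label{prop:4e}
In case {\rm(B)} we have $m=0$.
\end{proposition}

\begin{proof}
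Suppose that $m\ge1$.
Transport along a loop in $y$ over which $U^\circ$ returns to its initial branch
defines an area-preserving map $\mathfrak g$ of $(v,p)$, which we regard as a series in $1/p$.
The system involves $p$ only through $p^2$ and is invariant under \eqref{eq:sc}.
So if $\mathfrak g$ is not the identity, the leading term of $\mathfrak g-\mathrm{id}$
is the Hamiltonian vector field of a nonzero multiple of
\[
H_j=p^{1-2j}\,v^{1-(2m+2)j}
\]
for some $j\ge1$. We call $j$ the \emph{order} of $\mathfrak g$. We have
\begin{equation}\label{eq:br}
H_{j,p}H_{l,v}-H_{j,v}H_{l,p}=2m(j-l)H_{j+l}.
\end{equation}
A loop around $\tau=0$ gives a map $\mathfrak g_1$ of order $1$,
because $U^\circ$ has the nonzero residue $\frac{15}{2}\nu^2\eta_0v^{-2\mu}$.

We construct a second map at $\tau=\infty$. Up to a constant factor,
\[
U^\circ\d y\,\d v=(\zeta-\eta)^{\nu^2/2}(\zeta\eta)^{-\nu^2/2}B\,\d\zeta\,\d\eta,
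\qquad \eta=\eta_0v^{-2\mu}.
\]
Exchange the roles of $\zeta$ and $\eta$ by putting
$\hat y=\eta^{1/2}$, $\hat v=\zeta^{-1/(2\mu)}$ and $\hat\tau=1/\tau=\hat v^{-\mu}/\hat y$.
On a suitable branch $\psi=\hat\psi+i\pi/2$, where $\hat\psi=\operatorname{artanh}\hat\tau$. Hence
\[
B=(N_0\cosh2\nu\hat\psi+N_1\sinh2\nu\hat\psi)^2+\frac{4\nu^2\hat\tau^2\sin^2\varphi}{(1-\hat\tau^2)^2},
\]
with $N_0=\cos\pi\nu+i\cos\varphi\sin\pi\nu$ and $N_0^2-N_1^2=\sin^2\varphi$.
Since $\nu^2=2+2/(2m+1)$, the number $\nu$ lies between $1$ and $2$ and differs from $3/2$.
Thus $N_0\ne0$. The metric is a constant multiple of $\hat U\,\d\hat y\,\d\hat v$, where
\[
\hat U=\hat y\,(1-\hat\tau^2)^{\nu^2/2}B/N_0^2=\hat y+\sum_{j\ge1}C_j\,\hat v^{-j\mu}\hat y^{1-j},
\qquad C_2=\tfrac{15}{2}\nu^2\neq0 .
\]

Let $\mathfrak g_2$ be the map obtained by letting $\hat v$ go twice around a large circle.
Its term of order $1$ is generated by a multiple of $\oint\hat U\,\d\hat v$, which vanishes because $j\mu\ne1$ for all $j$.
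Nevertheless $\mathfrak g_2$ is not the identity.
To see this, use \eqref{eq:cs} and \eqref{eq:G} for $\hat U$, with $|s|>|\hat v|$ and $c$ large.
The shift $\sigma$ can be chosen single-valued on the loop,
since $\hat v^{-\mu}(\hat v-s)^{-3/2}$ contains only half-integer powers of $\hat v$.
So $s$ changes by
\[
\frac{C_2}{c^2}\oint\frac{\hat v^{-2m-1}}{\hat v-s}\,\d\hat v+O(c^{-3})
=-\frac{4\pi iC_2}{c^2s^{2m+1}}+O(c^{-3})\ne0 .
\]
The map is holomorphic for large $\hat y$ and large conjugate momentum, including infinite momentum.
Hence its expansion is nontrivial, and $\mathfrak g_2$ has an order $j_2\ge2$.

By \eqref{eq:br}, the iterated commutators of $\mathfrak g_1$ with $\mathfrak g_2$ have all orders $j>j_2$.
Let $\mathfrak g$ be one of them.
The series $F^\circ\circ\mathfrak g$ is an analytic continuation of $F^\circ$,
so it is a rational function of $p$ whose degree is at most that of $F^\circ$.
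After subtracting a constant, the leading term $f_0(v)p^d$ of $F^\circ$ is nonconstant.
The coefficient of $p^{d-2j}$ in $F^\circ\circ\mathfrak g-F^\circ$ is a nonzero monomial times
\[
d\bigl(1-(2m+2)j\bigr)f_0-(1-2j)\,vf_0',
\]
and all higher powers of $p$ are absent.
Since $m\ne0$, this expression vanishes identically for at most one $j$.
We have thus produced nonzero rational functions of bounded degree that vanish to arbitrarily high order at $p=\infty$.
This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The light rays of a Kerr metric are rationally integrable, by Carter's constant \cite{C}.

Conversely, suppose that the light rays of $g$ are rationally integrable.
By Propositions~\ref{prop:3c}, \ref{prop:4b} and \ref{prop:4e}, we have $\alpha=M(v-v_1)^{-1/2}$ for some $v_1\in\Cset$.
Comparing the coefficients of $\eta^{-3/2}$, we see that
\[
\xi=M/r+Mv_1\cos\theta/r^2+O(r^{-3}).
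\]
A translation in $z$ makes $v_1=ia$ purely imaginary.
The Kerr metric with parameters $(M,a)$ has these same two leading terms.
The preceding argument applies to it too, so it has the same function $\alpha$.
Since $\alpha$ determines the metric, the two metrics coincide for large $r$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:2} and Corollary~\ref{cor:ZV}}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
(i) A conformal Killing tensor defines a polynomial $F$ in the momenta which is constant along null geodesics.
By Theorem~\ref{thm:1}, $F|_{\cN}$ is a function of $E$ and $L$.
Restricting to one fibre of $\cN$, we see that this function is a polynomial.
Its difference from $F$ vanishes on $\cN$ and is therefore divisible by $H$.

(ii) We pass to leading terms as in Ziglin's lemma \cite{Z}.
Suppose that such an integral exists.
Replace the momenta by $\eps$ times themselves and expand in $\eps$.
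The coefficients are invariant first integrals which are rational in the momenta.
One of them, say $F$, satisfies
\[
\Theta=\d F\wedge\d H\wedge\d E\wedge\d L\not\equiv0 .
\]
Write $F=H^j\tilde F$, where $\tilde F$ has neither a zero nor a pole along $\cN$.
Then $\tilde F$ is a first integral.
By Theorem~\ref{thm:1}, $\tilde F|_{\cN}=R(E,L)$ for a rational function $R$.
Subtracting $H^jR(E,L)$ from $F$ increases $j$ and leaves $\Theta$ unchanged.
This step can be repeated indefinitely.
But $\Theta=H^j\,\d\tilde F\wedge\d H\wedge\d E\wedge\d L$ vanishes along $\cN$ to order at least $j$,
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ZV}]
The Zipoy--Voorhees metric has $w=0$ and
\[
f=\Bigl(\frac{r_++r_--2b}{r_++r_-+2b}\Bigr)^{\delta},\qquad
r_\pm^2=\rho^2+(z\pm b)^2,\qquad b>0.
\]
It satisfies \eqref{eq:AF} with $M=\delta b$. On the axis,
\[
\xi=\tanh\Bigl(\delta\operatorname{artanh}\frac bz\Bigr)=\frac{M}{z}+\frac{\delta(1-\delta^2)b^3}{3z^3}+\cdots .
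\]
A Kerr metric with this leading term and no term in $z^{-2}$ has $a=0$, and then $\xi=M/z$ on the axis.
So the metric is not Kerr for $\delta\ne0,\pm1$, and Theorems~\ref{thm:1} and \ref{thm:2} apply.
\end{proof}

\end{document}
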